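# Generic nonexistence of Klein–Gordon breathers at every amplitude and in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a generic nonlinearity, the real Klein–Gordon equation has no rapidly decaying breather, and no finite-energy breather whose period is not a multiple of the linear period $2\pi$. There is no restriction on dimension, amplitude or symmetry. In one dimension, under the usual focusing condition, the generic equation has no breather at all. The obstructions come from oscillating Helmholtz waves.

## 1. The problem and the results

A breather of

$$u_{tt}-\Delta u+u=f(u),\qquad x\in\mathbb R^N,\qquad f(0)=f'(0)=0, \tag{1}$$

is a real, localized, time-periodic, nonstationary solution. The one-dimensional sine-Gordon equation has explicit breathers. It has been expected since the 1980s [W, SK] that a typical equation (1) has none.

### Previous results

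- Coron [C] bounded the period from below when $N=1$. Pyke and Sigal [PS] obtained period constraints and exponential bounds in higher dimensions. Sigal [S] studied non-persistence under a Fermi golden rule condition.
- Denzler [D] and Birnir, McKean and Weinstein [BMW] proved that the explicit sine-Gordon family does not persist under nontrivial analytic perturbations. Kichenassamy [K] and Mandel [M] proved rigidity for breathers of special forms.
- Kowalczyk, Martel and Muñoz [KMM] excluded small odd breathers for $N=1$. Kowalczyk and Martel [KM] described possible one-dimensional breathers in the small-energy limit.
- The strongest generic result I know is due to Gomide, Guardia, Seara and Zeng [GGSZ]. Take $N=1$ and $f(s)=s^3/3+g(s)$, with $g=O(s^5)$ odd and analytic. For an open dense set of $g$, there are no **small, single-bump** breathers.

These results leave generic nonexistence open for large or multi-bump breathers, and for every $N\ge2$. Mandel and Scheider [MS] describe the existence of strongly localized breathers for $N\geq 2$ as "entirely unclear".

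### New results

Let $I=(-\ell,\ell)$ with $0<\ell\le\infty$. Let $C^2_*(I)$ be the space of real $C^2$ functions with $f(0)=f'(0)=0$, with the topology of $C^2$ convergence on compact sets.

A **breather** is a nonstationary real weak solution of (1), with minimal time period $T$, that belongs to $H^1((0,T)\times\mathbb R^N)$, is uniformly Hölder continuous, and takes values in a compact subset of $I$. For $N=1$, Hölder continuity is automatic in the energy class.

A breather is **exceptional** if $T\in2\pi\mathbb N$ and it fails to decay faster than every power of $|x|$.

A set $\mathcal D\subset C^2_*(I)$ is **rich** if the following holds. For every $\ell'<\ell$ and every odd continuous $h$ vanishing near $0$, there are $h_i\in\operatorname{span}\mathcal D$ with $(h_i(s)-h(s))/s\to0$ uniformly on $[-\ell',\ell']$. By Weierstrass's theorem, $\{s^{2k+1}:k\ge p\}$ is rich for every $p\ge1$.

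**Theorem 1.** Let $N\ge1$ and $f_0\in C^2_*(I)$. Let $X$ be a Banach or Fréchet space that is continuously embedded in $C^2_*(I)$ and is rich. Then for every $g$ in a dense $G_\delta$ subset of $X$, and every $\lambda\ne0$, equation (1) with $f=f_0+\lambda g$ has no non-exceptional breather.

The space $X$ may consist of $C^k$, smooth, analytic or entire functions. One may also require oddness, or vanishing to a given order at $0$.

**Theorem 2.** Let $N,p\ge1$ and $f_0\in C^2_*(\mathbb R)$. The same conclusion holds almost surely for

$$g(s)=\sum_{k\ge p}\xi_k\frac{s^{2k+1}}{(2k+1)!},$$

where the $\xi_k$ are independent and uniformly distributed in $[-1,1]$.

**Corollary 3.** In Theorem 1, let $N=1$, let every $g\in X$ be $o(s^3)$ at $0$, and suppose

$$f_0(s)=a_2s^2+a_3s^3+o(s^3),\qquad 10a_2^2+9a_3>0. \tag{2}$$

Then for every $g$ in a dense $G_\delta$ set and every $\lambda\ne0$, there is no breather at all.

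Condition (2) holds for the $\phi^4$ and sine-Gordon models. The corollary covers the class of [GGSZ] and removes both the smallness and the single-bump hypotheses.

I do not exclude exceptional breathers outside Corollary 3. Unlike the generic set in [GGSZ], mine is not shown to be open. The theorems also do not decide any prescribed equation, such as the unperturbed $\phi^4$ model.

### The idea

Mandel, Montefusco and Pellacci [MMP] showed that the localized radial solutions of a nonlinear Helmholtz equation $-\Delta u=g(u)$ oscillate with amplitude exactly of order $r^{(1-N)/2}$. Their device is to keep the nonlinear potential $G$ inside a weighted energy. The nonlinearity then enters the derivative of that energy only through $r^{-1}(2G-ug)$, however slowly $u$ decays.

The high time harmonics of a periodic solution of (1) solve Helmholtz equations, and I use this idea in the first of two main steps.

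First, a time-averaged, nonradial form of their energy identity shows that non-exceptional breathers decay exponentially. This step also draws on Morawetz's multiplier and the Froese–Herbst scheme [FH]; compare [PS].

Second, the linearized equation has many oscillating solutions $\Psi$ with nonzero $r^{(1-N)/2}$ amplitude. Each gives an obstruction $\int h(u)\Psi$ to perturbing $f$ in the direction $h$. For $h(u)=\operatorname{sgn}(u)|u|^z$ with $z$ nearly imaginary, the exponential tail of $u$ becomes an oscillation that resonates with $\Psi$. This shows that infinitely many obstructions are independent. Singularities of such Melnikov integrals were exploited for the explicit sine-Gordon breather in [BMW, D]. Here no formula for the breather is needed.

## 2. Notation

Put $\omega=2\pi/T$ and $\theta=\omega t\in\mathbb T=\mathbb R/2\pi\mathbb Z$, and give $\mathbb T$ total mass one. Unmarked integrals, and the norm $\|\cdot\|$ of $L^2$, are over $\mathbb T\times\mathbb R^N$. Write $x=r\sigma$ with $|\sigma|=1$, and set $\nabla=\nabla_x$, $\langle r\rangle=(1+r^2)^{1/2}$ and $\nu=(N-1)/2$. Equation (1) becomes

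$$Pu=f(u),\qquad P=P_\omega=\omega^2\partial_\theta^2-\Delta+1.$$

On the Fourier coefficient $w_m$ of $w=\sum w_m(x)e^{im\theta}$, the operator $P$ acts as $-\Delta+c_m$, where $c_m=1-m^2\omega^2$. Put $\mu_m=\sqrt{c_m}$ if $c_m>0$, and $k_m=\sqrt{-c_m}$ if $c_m<0$. *Threshold modes*, those with $c_m=0$, exist exactly when $T\in2\pi\mathbb N$.

Let $L^2_\beta$ have norm $\|w\|_\beta=\|e^{\beta r}w\|$, and let $\mathcal E=\bigcup_{\beta>0}L^2_\beta$.

An *end* $\Sigma$ is a connected component of $S^{N-1}$. There are two ends if $N=1$ and one otherwise. Let $\mathcal E_\beta(\Sigma)$ consist of those $w\in\mathcal E$ for which $e^{\beta r}w$ is square integrable on $\{\sigma\in\Sigma\}$.

## 3. Exponential localization

**Proposition 4.** Let $f\in C^2_*(I)$.

(a) Every non-exceptional breather satisfies $|u|\le Ce^{-\delta r}$ for some $\delta>0$, and $u_{\theta\theta}\in\mathcal E$.

(b) If $N=1$ and $f$ has an expansion as in (2), there are no exceptional breathers.

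**Proof.** Let $W\in C_c^3(\mathbb R^N)$ be radial and put $D=\operatorname{div}(Wx)$. For real $w\in H^1_{\rm loc}$ with $Pw\in L^2_{\rm loc}$, mollification and integration by parts give

$$\int Pw\,(rWw_r+\tfrac12Dw)=\int W|\nabla w|^2+rW'w_r^2-\tfrac14(\Delta D)w^2. \tag{3}$$

The part $\omega^2\partial_\theta^2+1$ contributes nothing, because the multiplier is skew-adjoint and commutes with it. With $F(s)=\int_0^sf$, we obtain

$$\int W|\nabla u|^2+rW'u_r^2=\int\tfrac14(\Delta D)u^2+\tfrac12D\,\big(uf(u)-2F(u)\big). \tag{4}$$

This is our form of the identity in [MMP].

Let $u^*(x)=\max_\theta|u|$, let $u^\flat$ be $u$ with its threshold modes removed, and let $d=\min_{c_m\ne0}|c_m|>0$. For $W\ge0$, test the $m$th equation with $W\bar u_m$, take real parts, and sum the absolute values over $m$. This gives

$$d\int W|u^\flat|^2\le\int W|\nabla u|^2+\tfrac12|\Delta W|u^2+CWu^*u^2. \tag{5}$$

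A cutoff extends (3)–(5) to the weights used below, since the integrals converge absolutely at each stage. Hölder continuity gives, for some $\kappa>0$,

$$u^*(x)^\kappa\le C\int_{\mathbb T\times B_1(x)}u^2. \tag{6}$$

In particular $u^*\to0$ at infinity.

*Step 1: polynomial decay.* Take $W=\big((1+r^2)/(1+\varepsilon r^2)\big)^s$ with $s>0$ and $0<\varepsilon<1$. Then $W'\ge0$, and $|\partial^\alpha W|\le C_{s,\alpha}\langle r\rangle^{-|\alpha|}W$ uniformly in $\varepsilon$. By (4) and (5),

$$\int W\big(|\nabla u|^2+|u^\flat|^2\big)\le C_s\int W\big(\langle r\rangle^{-2}+u^*\big)u^2 .$$

If there is no threshold mode, then $u^\flat=u$, and the right side can be absorbed outside a large ball. Otherwise $u$ decays rapidly by hypothesis. In both cases, letting $\varepsilon\to0$ gives $\langle r\rangle^s(u,\nabla u)\in L^2$ for all $s$. By (6), $u^*\le C\langle r\rangle^{-3}$.

*Step 2: exponential decay.* Let $s\in\mathbb N+\frac14$ with $s>2$. Put $W=r^{2s}$, $q=2s+N-2$ and $I_s=\|r^su\|^2$. Then $\frac14\Delta D=\frac12sq(q+2)r^{2s-2}$. Hardy's inequality gives

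$$2s\int r^{2s}u_r^2\ge\tfrac12sq^2I_{s-1}.$$

Hence (4) yields $\int r^{2s}|\nabla u|^2\le(sq+Cs)I_{s-1}$, and (5) yields $\|r^su^\flat\|^2\le Cs^2I_{s-1}$. The constants do not depend on $s$.

For a threshold mode we use Rellich's inequality $\|r^su_m\|\le16\|r^{s+2}\Delta u_m\|$. To verify it, put $r=e^t$. On spherical harmonics of degree $l$,

$$r^2\Delta=(\partial_t-l)(\partial_t+l+N-2).$$

After conjugation by $e^{(s+N/2)t}$, the Fourier symbol of each factor has modulus at least $1/4$.

Since $-\Delta u_m=f(u)_m$ and $|f(u)|\le Cr^{-3}|u|$, the threshold modes contribute at most $CI_{s-1}$. Thus $I_s\le Cs^2I_{s-1}$, and so $\|r^{k+1/4}u\|\le C^{k+1}k!$. Summing the exponential series gives $u\in\mathcal E$. Then (6) gives the pointwise bound.

*Step 3: time regularity.* If $w,Pw\in\mathcal E$, then

$$\|w\|_{H^1}\le C\big(\|w\|+\|\langle r\rangle Pw\|\big), \tag{7}$$

locally uniformly in $\omega>0$. Indeed, after mollifying, (3) with $W=1$ bounds $\nabla w$, and

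$$\omega^2\|w_\theta\|^2=\|\nabla w\|^2+\|w\|^2-\int wPw .$$

Apply (7) to the Fourier partial sums of $u_\theta$. This gives $u_{\theta\theta}\in L^2$. Integration by parts gives $\|u_\theta^2\|_{L^2(\mathbb T)}\le3u^*\|u_{\theta\theta}\|_{L^2(\mathbb T)}$, so $\partial_\theta^2[f(u)]\in\mathcal E$. The same argument now gives $u_{\theta\theta\theta}\in L^2$. Finally,

$$\|u_{\theta\theta}\|_{\beta/3}\le\|u\|_\beta^{1/3}\|u_{\theta\theta\theta}\|^{2/3}.$$

This proves (a).

*Proof of (b).* Let $n\omega=1$. In this part, $\langle\cdot\rangle$ denotes the mean in $\theta$. Multiplying the equation by $u_x$ shows that

$$Z(x)=\langle u_x^2\rangle-\sum c_m|u_m|^2+2\langle F(u)\rangle$$

is constant. It is integrable, so $Z=0$.

Write $u=U+v$, where $U$ consists of the modes $\pm n$, and put $\rho=\langle U^2\rangle$. Then $\langle U^3\rangle=0$ and $\langle U^4\rangle=\frac32\rho^2$. As $|x|\to\infty$,

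$$2\langle F(u)\rangle=2a_2\langle U^2v\rangle+\tfrac34a_3\rho^2+o\big(\rho^2+\langle v^2\rangle\big).$$

The function $v^0=a_2\rho-\frac{a_2}3(U^2-\rho)$ solves $(\omega^2\partial_\theta^2+1)v^0=a_2U^2$. Put $y=v-v^0$. Completing the square in $Z=0$ gives

$$\langle u_x^2\rangle-\sum c_m|y_m|^2+\big(\tfrac56a_2^2+\tfrac34a_3\big)\rho^2=o\big(\rho^2+\langle y^2\rangle\big).$$

Let $Y=(y_m)_{|m|<n}$. By (2), for large $|x|$,

$$\langle u_x^2\rangle+\langle v^2\rangle+\rho^2\le C|Y|^2 .$$

It follows that $f(u)-a_2U^2=o(|Y|)$ in $L^1(\mathbb T)$, and that

$$\rho''=4|u_n'|^2-4\operatorname{Re}\big(\bar u_nf(u)_n\big)=o(|Y|).$$

The equation therefore gives $y_m''=c_my_m+o(|Y|)$ for $|m|<n$. Hence $(|Y|^2)''\ge d|Y|^2$ for large $|x|$. Since $Y\to0$, the maximum principle shows that $Y$ decays exponentially. So $u\in\mathcal E$, and (6) finishes the proof. ∎

## 4. A linear decay lemma

Given a unit vector $\sigma$, let $\|w(s)\|$ denote the $L^2$ norm on the slice $\mathbb T\times\{x\cdot\sigma=s\}$.

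**Lemma 5.** Let $0<\alpha\le\beta$, $w\in\mathcal E_\alpha(\Sigma)$ and $\Phi=Pw\in\mathcal E_\beta(\Sigma)$. Suppose that

$$A_m(\sigma):=\int_{\mathbb R^N}e^{\mu_m\sigma\cdot y}\Phi_m(y)\,dy$$

vanishes on $\Sigma$ whenever $\alpha\le\mu_m<\beta$. Then, for $\sigma\in\Sigma$ and $0<\tau<\beta$,

$$\operatorname*{ess\,sup}_s e^{\tau s}\|w(s)\|\le\frac1\tau\int_{\mathbb R}e^{\tau t}\|\Phi(t)\|\,dt. \tag{8}$$

Moreover, $w\in\mathcal E_\gamma(\Sigma)$ for every $\gamma<\beta$.

**Proof.** Use coordinates $x=(s,x')$ with $s=x\cdot\sigma$, and take the Fourier transform in $(\theta,x')$. Then

$$-\hat w''+c\hat w=\hat\Phi,\qquad c=c_m+|\xi|^2 .$$

For $N=1$ the variable $\xi$ is absent. Write $\mu=\sqrt c$ when $c>0$. We claim that

$$J(\xi):=\int_{\mathbb R} e^{\mu t}\hat\Phi(t,m,\xi)\,dt=0\quad\text{on }\Omega=\{\xi:0<c<\beta^2\}.$$

The function $J$ is real analytic on $\Omega$. It vanishes where $\mu<\alpha$, by integration by parts against $w_m$. If $c_m<\alpha^2$, every component of $\Omega$ meets that open set, and the claim follows.

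If $\alpha^2\le c_m<\beta^2$, then $\Omega$ is a ball and $J$ is holomorphic near $0$. For small real $\eta$, the number $J(i\eta)$ is the value of $A_m$ at $\mu_m^{-1}\big(\sqrt{c_m-|\eta|^2},\eta\big)\in\Sigma$. So it is zero, and again $J\equiv0$.

Now solve the ordinary differential equation, using $\hat w\in L^2(ds)$.

- If $c\ge\tau^2$, then $\hat w(s)=\frac1{2\mu}\int_{\mathbb R} e^{-\mu|s-t|}\hat\Phi(t)\,dt$.
- If $0<c<\tau^2$, the same formula and $J=0$ give $\hat w(s)=-\int_s^\infty\frac{\sinh\mu(t-s)}{\mu}\hat\Phi(t)\,dt$.
- If $c=-k^2\le0$, then $\hat w(s)=-\int_s^\infty\frac{\sin k(t-s)}{k}\hat\Phi(t)\,dt$, because no nonzero homogeneous solution lies in $L^2(0,\infty)$. For $k=0$ the quotient means $t-s$.

In each case the kernel, multiplied by $e^{\tau(s-t)}$, has modulus at most $1/\tau$. Minkowski's inequality and Plancherel's theorem give (8).

For the last assertion choose $\gamma<\tau'<\tau<\beta$. There are finitely many $\sigma_i\in\Sigma$ with $\gamma r\le\tau'\max_i\sigma_i\cdot x$ on the cone over $\Sigma$. Apply (8) in these directions and integrate in $s$. ∎

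For $\alpha=\beta$ the hypothesis on $A_m$ is empty. Applying the proof at each end and using (7), we get

$$\|w\|_{\beta/2}+\|w\|_{H^1}\le C_\beta\|P_\omega w\|_\beta\qquad\text{if } w,\,P_\omega w\in L^2_\beta. \tag{9}$$

The constant is locally uniform in $\omega>0$, including at threshold frequencies.

## 5. The tail of a breather

In this section and the next, $u$ is a continuous nonstationary solution, with values in a compact subset of $I$ and $|u|\le Ce^{-\delta r}$. In far-field expansions, $o(1)$ denotes a function whose $L^2(dr\,d\theta\,d\sigma)$ norm on $R<r<R+1$ tends to zero as $R\to\infty$.

For $\zeta>0$ or $\zeta=ik$ with $k>0$, the operator $-\Delta+\zeta^2$ has the standard fundamental solution

$$G_\zeta=\kappa_\zeta r^{-\nu}e^{-\zeta r}\big(1+O(1/r)\big),\qquad\kappa_\zeta\ne0 .$$

If $\phi=\phi(x)$ belongs to $\mathcal E_\beta(\Sigma)$ with $\beta>\operatorname{Re}\zeta$, then on $\Sigma$

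$$r^\nu e^{\zeta r}(G_\zeta*\phi)(r\sigma)=\kappa_\zeta\int_{\mathbb R^N} e^{\zeta\sigma\cdot y}\phi(y)\,dy+o(1). \tag{10}$$

Indeed, the part of $G_\zeta$ in the unit ball contributes an element of $\mathcal E_\beta(\Sigma)$, by Young's inequality. Dominated convergence applies to the rest.

**Lemma 6.** For each end $\Sigma$ there are an integer $n\ge1$ with $c_n>0$ and a continuous function $A$, nonzero almost everywhere on $\Sigma$, such that, with $\mu=\mu_n$,

$$r^\nu e^{\mu r}u=a(\theta,\sigma)+o(1),\qquad a=\operatorname{Re}\big(A(\sigma)e^{in\theta}\big).$$

**Proof.** Let $\mu=\sup\{\alpha:u\in\mathcal E_\alpha(\Sigma)\}>0$. We first show that $\mu<1$.

Suppose not, and let $v=u(\theta+\theta_0,x)-u(\theta,x)$. Then $v_0=0$ and $|Pv|\le Ce^{-\delta r}|v|$. Choose a positive $\alpha<1$ larger than every $\mu_m$ with $m\ne0$. Then $v\in\mathcal E_\alpha(\Sigma)$ and $Pv\in\mathcal E_{\alpha+\delta}(\Sigma)$. The hypothesis of Lemma 5 can concern only $m=0$, and $(Pv)_0=0$. Hence $v\in\mathcal E_{\alpha+\delta/2}(\Sigma)$.

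By iteration, (8) holds for $v$ and every $\tau>0$, with a finite left side $S_\tau$. It gives

$$S_\tau\le \frac C\tau S_\tau\int_{\mathbb R} e^{-\delta|t|}\,dt .$$

For large $\tau$ this forces $v=0$. Since $\theta_0$ is arbitrary, $u$ is stationary, a contradiction.

Now choose $0<\alpha<\mu<\beta<\alpha+\delta$ so that $[\alpha,\beta)$ contains no $\mu_m$ different from $\mu$. Then $f(u)\in\mathcal E_\beta(\Sigma)$. By the definition of $\mu$, the hypothesis of Lemma 5 must fail for $u$. So $\mu=\mu_n$ for some $n\ge1$, and $A_n=\overline{A_{-n}}$ does not vanish identically on $\Sigma$. Being analytic, it is nonzero almost everywhere there.

Lemma 5 does apply to $u$ with the modes $\pm n$ removed. That function therefore lies in $\mathcal E_\gamma(\Sigma)$ for some $\gamma>\mu$. Apply (10) to $u_n=G_\mu*f(u)_n$ to finish. ∎

## 6. Infinitely many obstructions

Let $V=f'(u)$ and $\mathcal L=P-V$.

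**Proposition 7.** If $\mathcal D$ is rich, then

$$\mathcal N=\{h\in\operatorname{span}\mathcal D:\ h(u)=\mathcal Lw\text{ for some }w\in\mathcal E\}$$

has infinite codimension in $\operatorname{span}\mathcal D$.

**Proof.** Fix an end $\Sigma$ and take $n,\mu,a$ from Lemma 6. Put $h_z(s)=\operatorname{sgn}(s)|s|^z$, with $h_z(0)=0$.

*Step 1: free waves.* Let $S$ be the infinite set of integers $m=ln$ with $l>0$ odd and $m\omega>1$. For $m\in S$ put

$$\tau_m=k_m/\mu,\qquad B_m(\sigma)=\int_{\mathbb T}h_{i\tau_m}(a(\theta,\sigma))e^{im\theta}\,d\theta .$$

For odd $l$ and $\tau>0$, Cauchy's beta integral gives

$$\int_{\mathbb T}h_{i\tau}(\cos\theta)e^{il\theta}d\theta=\frac{2^{-i\tau}\,\Gamma(1+i\tau)}{\Gamma\big(1+\frac{i\tau+l}2\big)\,\Gamma\big(1+\frac{i\tau-l}2\big)}\ne0 .$$

Since $a=|A|\cos(n\theta+\arg A)$, it follows that $B_m\ne0$ almost everywhere. Choose a smooth $b_m$ on $S^{N-1}$, supported in $\Sigma$, with $\int_\Sigma B_mb_m\ne0$.

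Let $H_m$ be a constant multiple of $e^{im\theta}\int_{S^{N-1}}e^{ik_mx\cdot\sigma}b_m(\sigma)\,d\sigma$. Then $PH_m=0$. By stationary phase, or directly if $N=1$, the constant can be chosen so that

$$r^\nu H_m=e^{im\theta}\big(e^{ik_mr}b_m(\sigma)+C_me^{-ik_mr}b_m(-\sigma)\big)+o(1).$$

*Step 2: waves of the linearized equation.* Define a right inverse $\mathcal G$ of $P$ mode by mode. Convolve with $G_{\mu_m}$ if $c_m>0$, with $G_{ik_m}$ if $c_m<0$, and with the fundamental solution of $-\Delta$ if $c_m=0$.

The Agmon–Hörmander resolvent estimate [AH], after rescaling, states that for $k\ge k_*>0$

$$\sup_{R\ge1}R^{-1/2}\|G_{ik}*\phi\|_{L^2(|x|<R)}\le C(N,k_*)\,k^{-1}\|\langle r\rangle\phi\|_{L^2(\mathbb R^N)}. \tag{11}$$

Fix $0<\beta<\delta$. Each mode of $\mathcal G$ maps $L^2_\beta$ continuously into $H^2_{\rm loc}$, with at most polynomial growth. So each mode of $e^{-\delta r}\mathcal G$ is compact on $L^2_\beta$. By (11), their norms tend to zero as $|m|\to\infty$. Since $|V|\le Ce^{-\delta r}$, the operator $V\mathcal G$ is compact on $L^2_\beta$.

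By the Fredholm alternative, the equation

$$\phi-V\mathcal G\phi=VH,\qquad H=\sum_{m\in S}t_mH_m\quad\text{(a finite sum)},$$

is solvable for $H$ in a subspace of finite codimension, and $\phi$ can be chosen linear in $H$. For threshold modes we also require $\int\phi_m\,dx=0$ and $\int x\phi_m\,dx=0$. These are finitely many linear conditions, so an infinite-dimensional space $\mathcal H$ of functions $H$ remains.

For $H\in\mathcal H$ put $\Psi=H+\mathcal G\phi$. Then $\mathcal L\Psi=0$.

Every mode $\Psi_m$ with $c_m\ge0$ lies in $L^2$. This is clear for $c_m>0$. For $c_m=0$, split the kernel into a compactly supported part and a smooth part with second derivatives $O(\langle r\rangle^{-N})$. Taylor's formula and the moment conditions show that the latter contributes $O(\langle r\rangle^{-N})$.

For $c_m<0$, (10) gives

$$r^\nu\Psi_m=t_me^{ik_mr}b_m(\sigma)+e^{-ik_mr}b_m^-(\sigma)+o(1) \tag{12}$$

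with a bounded function $b_m^-$. The first term is absent if $m\notin S$. By (11),

$$\int_{r<R}|\Psi|^2\le CR\qquad(R\ge1). \tag{13}$$

Define $M_H(h)=\int h(u)\Psi$. This functional vanishes on $\mathcal N$. Indeed, if $h(u)=\mathcal Lw$ with $w\in\mathcal E$, then $Pw\in\mathcal E$, and (13) justifies integration by parts after mollifying and cutting off $w$.

*Step 3: resonance.* Suppose that $M_H$ vanishes on $\mathcal D$. We show that $H=0$.

By (13), $|u|^\eta\Psi\in L^1$ for every $\eta>0$. Richness gives $M_H(h)=0$ for every odd continuous $h$ vanishing near $0$. Dominated convergence then gives

$$\int h_z(u)\Psi=0\qquad(\operatorname{Re}z>0). \tag{14}$$

Fix $m\in S$, put $\tau=\tau_m$ and $z=\eta+i\tau$, and let $\eta\downarrow0$. Let $a_\eta$ and $\Psi_\eta$ be the functions $r^\nu e^{\mu r}u$ and $r^\nu e^{-i\mu\tau r}\Psi$, evaluated at $r=s/\eta$. Consider the finite measure $d\mathfrak m=e^{-\mu s/2}ds\,d\theta\,d\sigma$ on $(0,\infty)\times\mathbb T\times\Sigma$. A change of variables gives

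$$\eta^{1+\nu-\nu z}\int_{\sigma\in\Sigma}h_z(u)\Psi=\int s^{\nu-\nu z}e^{-\mu s/2}\;h_z(a_\eta)\;\Psi_\eta\;d\mathfrak m. \tag{15}$$

We pass to the limit in the three factors.

1. The factor $s^{\nu-\nu z}e^{-\mu s/2}$ is uniformly bounded and converges pointwise.
2. By Lemma 6, $a_\eta\to a$ in $L^2(\mathfrak m)$. Since $a\ne0$ almost everywhere, $h_z(a_\eta)\to h_{i\tau}(a)$ in measure. For $\eta\le\frac12$ we have $|h_z(a_\eta)|^4\le1+a_\eta^2$. So the convergence is strong in $L^2(\mathfrak m)$.
3. By (13), $\Psi_\eta$ is bounded in $L^2(\mathfrak m)$, so its weak limit can be computed mode by mode. Since $\mu\tau=k_m$, (12) and the Riemann–Lebesgue lemma give $\Psi_\eta\rightharpoonup t_mb_m(\sigma)e^{im\theta}$.

Hence (15) converges to

$$t_m\,\frac{\Gamma(1+\nu-i\nu\tau)}{\mu^{1+\nu-i\nu\tau}}\int_\Sigma B_mb_m .$$

If $N=1$, make the same calculation at the other end, with the same $z$ and with that end's own $\mu$ and $a$. All the amplitudes $b_{m'}$ vanish there, so that limit is zero.

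Now (14) forces $t_m=0$. Since $m\in S$ was arbitrary, $H=0$.

Thus the $M_H$ form an infinite-dimensional space of linear functionals on $(\operatorname{span}\mathcal D)/\mathcal N$. This quotient is therefore infinite-dimensional. ∎

## 7. Proof of the theorems

The last step is a Lipschitz version of the Sard–Smale argument.

Choose $\ell_j<\ell$ with $\ell_j\uparrow\ell$. Let $K_j$ be the set of triples $(\lambda,\omega,u)$ with $|\lambda|,\omega\in[1/j,j]$ and

$$|u|\le\min(\ell_j,\,je^{-r/j}),\qquad [u]_{C^{0,1/j}}\le j,\qquad\|u_{\theta\theta}\|_{1/j}\le j,\qquad\sup|u-u_0|\ge1/j .$$

Here $u_0$ is the mean of $u$ in $\theta$. By the Arzelà–Ascoli theorem and weak lower semicontinuity, $K_j$ is compact for uniform convergence of $u$. The set

$$Z_j=\{(g,\lambda,\omega,u)\in X\times K_j:\ P_\omega u=f_0(u)+\lambda g(u)\}$$

is closed. The projection $\pi:Z_j\to X$ is a closed map, because $K_j$ is compact. By Proposition 4(a), every $g$ that admits a non-exceptional breather for some $\lambda\ne0$ lies in $\bigcup_j\pi(Z_j)$.

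**Lemma 8.** Let $\mathcal D\subset X$ be rich and let $\mathbf z\in Z_j$. There are a closed neighbourhood $\mathcal U$ of $\mathbf z$ in $Z_j$ and a nonzero space $E$, spanned by finitely many elements of $\mathcal D$, such that $\pi(\mathcal U)$ meets every translate of $E$ in a Lebesgue null set.

**Proof.** Write $\mathbf z=(g,\lambda,\omega,u)$, let $\mathcal L=P_\omega-V$ be the linearized operator at $\mathbf z$, and put $\beta=1/(2j)$. Let $\mathcal K$ be the real kernel of $\mathcal L$ in $L^2_{\beta/2}$. For $w\in\mathcal K$, (9) gives

$$\|w\|_{\beta/4}+\|w\|_{H^1}\le C\|Vw\|_{\beta/2}\le C\|w\| .$$

For $\gamma>0$, the space $H^1\cap L^2_\gamma$ embeds compactly in $L^2$. So $\mathcal K$ is finite-dimensional. Let $\Pi$ be the orthogonal projection of $L^2$ onto $\mathcal K$.

By Proposition 7, we can choose $E$, spanned by elements of $\mathcal D$, with

$$\dim E=\dim\mathcal K+3,\qquad E\cap\mathcal N=\{0\}.$$

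Fix a norm $|\cdot|$ on $E$. For $\mathbf z_i=(g_i,\lambda_i,\omega_i,u_i)\in Z_j$, define $\Lambda\mathbf z_i=(\lambda_i,\omega_i^2,\Pi u_i)$. We claim that on some closed neighbourhood $\mathcal U$ of $\mathbf z$,

$$|g_1-g_2|\le C|\Lambda\mathbf z_1-\Lambda\mathbf z_2|\qquad\text{whenever }g_1-g_2\in E. \tag{16}$$

Suppose not. Then there are sequences $\mathbf z_1,\mathbf z_2\to\mathbf z$ (we omit the sequence index) with $0\ne g_1-g_2\in E$ and $|\Lambda\mathbf z_1-\Lambda\mathbf z_2|/|g_1-g_2|\to0$. Put

$$\rho=|g_1-g_2|+\|u_1-u_2\|,\qquad h=\frac{g_1-g_2}\rho,\qquad w=\frac{u_1-u_2}\rho .$$

Subtracting the two equations gives

$$P_{\omega_1}w=\widetilde Vw+\lambda_1h(u_2)+\frac{\lambda_1-\lambda_2}\rho\, g_2(u_2)-\frac{\omega_1^2-\omega_2^2}\rho\,\partial_\theta^2u_2,$$

where

$$\widetilde V=\int_0^1(f_0+\lambda_1g_1)'\big(u_2+t(u_1-u_2)\big)\,dt .$$

We have $|\widetilde V|\le Ce^{-2\beta r}$, and $\widetilde V\to V$ uniformly. The right side of the equation is therefore bounded in $L^2_\beta$, and its last two terms tend to zero there.

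Each $w$ lies in $L^2_\beta$, so (9) bounds the sequence in $H^1\cap L^2_{\beta/2}$. Along a subsequence, $w$ converges in $L^2$ and $h$ converges in $E$. The limits satisfy

$$w\in L^2_{\beta/2},\qquad\mathcal Lw=\lambda h(u),\qquad\Pi w=0,\qquad|h|+\|w\|=1 .$$

Since $\lambda\ne0$, we get $h\in E\cap\mathcal N$, so $h=0$. Then $w\in\mathcal K$, so $w=\Pi w=0$. This contradiction proves (16).

By (16), the intersection of $\pi(\mathcal U)$ with a translate of $E$ is a Lipschitz image of a subset of $\mathbb R^2\times\mathcal K$. That space has dimension $\dim E-1$, so the intersection is null. ∎

**Proof of Theorem 1.** Take $\mathcal D=X$. Each set $\pi(\mathcal U)$ from Lemma 8 is closed and has empty interior.

Fix $g\in X$. Cover the compact fibre $\pi^{-1}(g)\subset Z_j$ by the interiors of finitely many such neighbourhoods $\mathcal U_i$. The rest of $Z_j$ has a closed projection that misses $g$. So, near $g$, the set $\pi(Z_j)$ is contained in the nowhere dense set $\bigcup_i\pi(\mathcal U_i)$.

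Thus each $\pi(Z_j)$ is closed and nowhere dense. By Baire's theorem, $X\setminus\bigcup_j\pi(Z_j)$ is a dense $G_\delta$ set. ∎

**Proof of Theorem 2.** Let $X$ be the Fréchet space of entire functions that are real on $\mathbb R$ and satisfy $g(0)=g'(0)=0$. Let $\mathcal D=\{s^{2k+1}:k\ge p\}$.

Each $Z_j$ is separable and metrizable, so countably many neighbourhoods $\mathcal U$ from Lemma 8 cover it. For each of them, condition on all the $\xi_k$ except the finitely many whose monomials span $E$. Lemma 8 and Fubini's theorem give $\mathbb P(g\in\pi(\mathcal U))=0$. Taking the countable union over $\mathcal U$ and $j$ finishes the proof. ∎

**Proof of Corollary 3.** Every $f_0+\lambda g$ has the expansion (2). Combine Theorem 1 with Proposition 4(b). ∎
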